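\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,titlesec}

\titleformat{\section}[block]{\sc\large\filcenter}{\S\thesection.}{.5em}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{subsec}[theorem]{\S\hspace{-0.02in}}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\mc{\mathcal}
\def\OO{\mathcal{O}}
\def\MM{\mathfrak{M}}
\def\dbar{\bar\partial}
\def\ve{\varepsilon}
\def\ev{\mathrm{ev}}
\def\Ds{\Delta^{\mathrm{sep}}}
\def\Dt{\Delta^{\mathrm{tail}}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cone}{cone}
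\DeclareMathOperator{\tr}{tr}

\title{\sf Quantum Sheaf Cohomology of Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rational curves are expected to deform the algebra $H^*(X,\wedge^*E^\vee)$ of an anomaly-free vector bundle $E$ into a ``quantum sheaf cohomology.'' A mathematical definition has been available for deformed tangent bundles of toric varieties, through the linear $\sigma$-model. We construct quantum sheaf cohomology from stable maps, for every anomaly-free bundle on every Fano manifold without rational curves of anticanonical degree one. The moduli spaces may be obstructed. The instanton integrand has logarithmic poles along their boundary, and its residues lead to an $A_\infty$-algebra in which the Dolbeault differential is corrected together with the product. The cohomology is a graded commutative Frobenius algebra.

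For the tangent bundle we recover quantum cohomology. For deformed tangent bundles of products of projective spaces we recover the ring of the linear $\sigma$-model. The construction extends to bundles restricted to zero loci in flag varieties, including Calabi--Yau hypersurfaces. An example shows that the corrected differential can annihilate all of the classical cohomology.
\end{abstract}

\section{Introduction}

A \emph{half-twisted $\sigma$-model} is a quantum field theory attached to a compact K\"ahler manifold $X$ and a holomorphic vector bundle $E$ that is \emph{omalous}, i.e.
\begin{equation}\label{omalous}
c_1(E)=c_1(TX),\qquad c_2(E)=c_2(TX).
\end{equation}
In perturbation theory its observables are the cohomology of a sheaf of chiral differential operators on $\Pi E$.~\cite{Kapustin,Witten,Tan} Cheung \cite{Cheung} gave a Dolbeault model of this sheaf, in which (\ref{omalous}) is the condition for a differential and a compatible conformal structure to exist. In conformal weight zero his model is the Dolbeault algebra $\Omega^{0,*}(X;\wedge^*E^\vee)$, with cohomology
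\begin{equation}\label{classical}
H^*(X,\wedge^*E^\vee)=\bigoplus_{p,q}H^q(X,\wedge^pE^\vee).
\end{equation}
The full theory also receives contributions from \emph{instantons}, the rational curves in $X$. Physicists predict that they deform (\ref{classical}) into a ring called \emph{quantum sheaf cohomology}, which for $E=TX$ is quantum cohomology.~\cite{ABS,KS,ADE}

Katz and Sharpe \cite{KS} described the instanton integrand on the space of maps from a smooth curve. Donagi, Guffin, Katz and Sharpe \cite{DGKS} gave a rigorous theory for deformations of the Euler sequence of a toric variety, using the toric moduli spaces of the linear $\sigma$-model. Further linear models, such as Grassmannians, have been computed by physical methods.~\cite{CGJS,GLS} The authors of \cite{DGKS} point out that the nonlinear theory, which should apply to a general omalous bundle, has no mathematical version; see also \cite{Guffin}. They suggest that it should be built on stable maps and should agree with the linear theory after a change of variables. We know of no later construction.

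The main goal of this paper is to build that theory when $X$ is a Fano manifold with
\begin{equation}\label{index}
-K_X\cdot C\geq2\quad\text{for every rational curve }C\subset X.
\end{equation}
This includes all flag varieties and all Fano manifolds of index at least two, in particular the spin ones. The bundle may have any rank and need not be a deformation of $TX$. We impose (\ref{omalous}) in a $K$-theoretic form (Definition \ref{anomalyfree}), which on a flag variety is equivalent to (\ref{omalous}).

The difficulty is that the integrand is not regular on the space of stable maps. The measure has double poles where the curve grows a tail without marked points, and simple poles where a node separates the marked points. Under (\ref{index}), fermion zero modes on the tail cancel the double poles (Lemma \ref{berezin}). The simple poles remain, and their residues are compositions of integrands of the same kind. Integration over $\overline M_{0,k+1}(X,d)$ therefore gives the operations
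\[
m_1=\dbar+\sum_{d>0}t^d\,m_{1,d},\qquad m_2=\wedge+\sum_{d>0}t^d\,m_{2,d},\qquad m_3,\ \ldots
\]
of an $A_\infty$-algebra (Theorem \ref{Ainfty}). On a flag variety these are explicit, absolutely convergent integrals of Dolbeault forms. In general the moduli spaces are derived, and we first transfer the integrand to an ambient projective space (Lemma \ref{push}). The cohomology $QH_t(X,E)$ of $m_1$ is a graded commutative Frobenius algebra. If (\ref{classical}) has no odd part, it is a flat deformation of (\ref{classical}), as predicted (Theorem \ref{main}).

We then compare this algebra with the known ones. For $E=TX$ it is quantum cohomology (Theorem \ref{GW}). On products of projective spaces it is the ring of \cite{DGKS}, which confirms their suggestion in that case (Example \ref{products}). A variant treats bundles restricted to zero loci in flag varieties, whether or not these are Fano (Proposition \ref{zero}). The correction to the differential cannot be omitted: for $E=\OO(1)^{n+1}$ on $\PP^n$ it makes $1$ exact (Example \ref{vanishing}). Instanton corrections to the supercharge were anticipated in \cite{Witten,TY,FLN}, and the lifting of classes in (\ref{classical}) in \cite{GJS}.

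Three things are not done here. We treat only conformal weight zero. We do not treat general pairs $(X,E)$ that violate (\ref{index}). Finally, when $X$ is not a flag variety the construction uses a pluri-anticanonical embedding, and we do not compare different embeddings.

The appendix contains the homotopy theory needed for obstructed moduli spaces. For flag varieties all the stacks are classical and all the compatibilities are equalities.

\vspace{0.05in}\noindent{\bf Conventions.}
We work over $\C$, and functors on complexes are derived. A flag variety is any projective rational homogeneous variety. For a perfect complex $F$ we put $\Det F=(\det F)[\operatorname{rk}F]$. For $E$ of rank $r$ we put
\[
V=\Sym(E^\vee[1])=\bigoplus_{p=0}^r\wedge^pE^\vee[p]
\]
and call $p$ the \emph{fermion number}. Thus $H^q(X,\wedge^pE^\vee)$ has degree $q-p$. Likewise $dz$ has degree $-1$ and $d\bar z$ has degree $1$. Signs follow the Koszul rule. Integrals carry one constant factor for each complex dimension, chosen so that the current $\dbar(dz/z)$ has integral $1$.

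\section{Kernels and $A_\infty$-Algebras}

This section shows that a family of integrands with a suitable factorization property defines an $A_\infty$-algebra. Throughout, $Y$ is a flag variety, and degrees of curves are measured by a fixed rational ample class.

\begin{subsec}\label{maps}{\bf Stable maps.}
For $k\geq1$, let $\MM_k$ be the stack of nodal genus zero curves with an \emph{output} point $p_0$ and \emph{input} points $p_1,\ldots,p_k$. A node is \emph{separating} if there are marked points on both sides of it. Otherwise the unmarked side is a \emph{tail}. The boundary of $\MM_k$ is accordingly a normal crossings divisor $\Ds+\Dt$.

For $(k,d)\neq(1,0)$, let $P_{k,d}=\overline M_{0,k+1}(Y,d)$. This is a smooth proper Deligne--Mumford stack.~\cite{FP} Since $TY$ is globally generated, the curve and $\ev_0$ define a smooth map $P_{k,d}\to\MM_k\times Y$. By homogeneity, $\ev_0$ is a locally trivial fibration, compatibly with the boundary.
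\end{subsec}

\begin{subsec}\label{trees}{\bf Trees.}
A \emph{tree} $\tau$ is a rooted tree with one output leg, in which each vertex $v$ has $k_v\geq1$ incoming edges or legs and a degree $d_v\geq 0$, with $(k_v,d_v)\neq(1,0)$. Let $\MM_\tau=\prod_v\MM_{k_v}$, and let $P_\tau$ be the fibre product of the $P_{k_v,d_v}$ over one copy of $Y$ for each edge. If $\tau$ has $k$ inputs and total degree $d$, gluing maps $P_\tau$ to $P_{k,d}$, and $\Dt$ pulls back to the sum of the tail divisors of the vertices.

By stability, a separating node is determined by the inputs and the degree lying beyond it. Hence $\Ds\subset P_{k,d}$ has simple normal crossings. Its branches are the $P_\tau$ with one edge, and their $s$-fold intersections are the $P_\tau$ with $s$ edges. For a tree with one edge we write $C=C'\cup C''$, where the output of $C''$ is glued to an input of $C'$, and we use primes in the same way for all other data.
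\end{subsec}

\begin{subsec}{\bf Determinant lines.}
For a perfect complex $G$ on a family of such curves, put
\[
F(G)=R\Gamma\big(C,G(-p_0)\big),\qquad \delta(G)=\Det F(G)^\vee.
\]
If $f$ is the universal map, we abbreviate $\delta(f^*G)$ to $\delta(G)$. On $C'\cup C''$ there is an exact triangle $F''\to F\to F'$, so that
\begin{equation}\label{detglue}
\delta(G)=\delta'(G)\otimes\delta''(G).
\end{equation}
\end{subsec}

\begin{defn}\label{kernel}
Let $\mc V$ be a bounded complex of vector bundles on $Y$. Put
\[
\mc H(\mc V)=\mc Hom\Big(\bigotimes_{i=1}^k\ev_i^*\mc V,\ \ev_0^*\mc V\Big),\qquad
\mc K_\tau=\Omega^{0,*}\big(P_\tau;\ \mc H(\mc V)\otimes\delta(TY)(-2\Dt)\big).
\]
A \emph{kernel} for $\mc V$ is a family of $S_k$-invariant cocycles $c_{k,d}\in\mc K_{k,d}$ of total degree zero such that
\[
c|_{P_\tau}=c'\circ c''
\]
for every tree $\tau$ with one edge.
\end{defn}

{\it Preparation.}
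Let $\widetilde\MM_k\to\MM_k$ be the $\C^*$-bundle of nonzero tangent vectors at $p_0$. Its logarithmic tangent complex is $F(T_C)[1]$, where $T_C=\omega_C(\sum p_i)^{-1}$. So invariant logarithmic top forms on $\widetilde\MM_k$ are sections of $\delta(T_C)^{-1}$. On a smooth curve the tangent vector determines a coordinate $z$, up to translation, with $p_0=\infty$. The smooth curves thus form the space $H_k$ of $k$ distinct points of $\C$ modulo translation. On it consider the Parke--Taylor form
\[
\varpi_k=d\log(z_2-z_1)\wedge\cdots\wedge d\log(z_k-z_{k-1}),\qquad\varpi_1=1.
\]
For stable curves the residues of such forms are well known; see \cite{Getzler}. We need unstable curves too.

\begin{lemma}\label{PT}
The form $\varpi_k$ extends to a section of $\delta(T_C)^{-1}(\Dt)$ on $\MM_k$. On curves $C'\cup C''$ it vanishes unless the inputs of $C''$ form an interval $\{j,\ldots,j+k''-1\}$, in which case it equals $(-1)^{(k'-j)(k''-1)}\varpi_{k'}\varpi_{k''}$.
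\end{lemma}

\begin{proof}
It suffices to work at the generic points of the boundary.

A chart at a tail is obtained by blowing up the point $(z,\ve)=(y,0)$ in a constant family. The coordinate on the tail is $(z-y)/\ve$. Its affine changes act on the parameters $(y,\ve)$ through the vector fields $\ve\partial_y$ and $\ve\partial_\ve$, and $\widetilde\MM_k$ is \'etale locally the quotient by this action. As a section of the canonical bundle of the quotient stack, $\varpi_k$ is therefore $\varpi_k\wedge dy\wedge d\ve/\ve^2$. This is a double pole, i.e.~a simple pole of a logarithmic form.

A chart at a separating node is a neighborhood of $\ve=0$ in $[(H_{k'}\times H_{k''}\times\C)/\C^*]$. For $\ve\neq0$ one replaces a point $z_j$ of the first configuration by the points $z_j+\ve w_a$, where $w$ is the second configuration, normalized by $w_1=0$. Under (\ref{detglue}), the forms $d\log\ve(w_a-w_b)$ correspond to the forms $d\log(w_a-w_b)$ on $H_{k''}$. A factor of $\varpi_k$ involving two inputs of $C''$ is of this kind. Every other factor restricts at $\ve=0$ to a form on $H_{k'}$. If the inputs of $C''$ are not an interval, there are at least $k'$ factors of the latter kind, while $\dim H_{k'}=k'-1$. Otherwise the factors are those of $\varpi_{k'}$ and $\varpi_{k''}$, and reordering them gives the sign.
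\end{proof}

\begin{subsec}\label{operations}{\bf The operations.}
Let $c$ be a kernel, and let $A=\Omega^{0,*}(Y;\mc V)$ with total differential $D$. Let $\widetilde P_{k,d}\to P_{k,d}$ be the pullback of $\widetilde\MM_k$, and $e$ the generator of the $\C^*$-action that scales $z$. The logarithmic tangent bundle of $\widetilde P_{k,d}$ relative to $\ev_0$ is
\begin{equation}\label{logT}
\cone\big(F(T_C)\to F(f^*TY)\big).
\end{equation}
By Lemma \ref{PT}, $\varpi_kc_{k,d}$ is a relative logarithmic top form that vanishes along $\Dt$. Hence
\[
\gamma_{k,d}=\iota_e(\varpi_k\,c_{k,d})
\]
is a relative top form on $P_{k,d}$, with coefficients in $\Omega^{0,*}(\mc H(\mc V))$, whose only singularities are logarithmic poles along $\Ds$. Define
\begin{equation}\label{mkd}
m_{k,d}(a_1,\ldots,a_k)=\ev_{0*}\,\gamma_{k,d}(\ev_1^*a_1,\ldots,\ev_k^*a_k).
\end{equation}
Logarithmic poles are absolutely integrable, and the result is smooth by \S\ref{maps}. So $m_{k,d}:A^{\otimes k}\to A$ is an operation of degree $2-k$. For a formal variable $t$ put
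\[
m_1=D+\sum_{d>0}t^dm_{1,d},\qquad m_k=\sum_{d\geq0}t^dm_{k,d}\quad(k\geq2).
\]
\end{subsec}

\begin{theorem}\label{Ainfty}
The product $m_2$ is graded commutative, and for every $k\geq1$
\[
\sum_{a+b+l=k}(-1)^{a+bl}\,m_{a+1+l}\big(1^{\otimes a}\otimes m_b\otimes1^{\otimes l}\big)=0.
\]
\end{theorem}

\begin{proof}
Both $c_{2,d}$ and $\varpi_2$ are invariant under the exchange of $p_1$ and $p_2$. This gives commutativity.

For a smooth form $\eta$ with logarithmic poles as above, the Cauchy--Pompeiu formula reads
\[
\dbar\,\ev_{0*}\eta=\ev_{0*}\dbar\eta+\sum_\tau\ev_{0*}\Res_{P_\tau}\eta,
\]
where $\tau$ runs over trees with one edge. On $P_\tau$, the bundle (\ref{logT}) is an extension of the corresponding bundle of $C'$ by that of $C''$. In the chart of Lemma \ref{PT}, $e$ maps to $e'$, and $e''$ is the normal logarithmic vector field $\ve\partial_\ve$. Taking the residue is therefore contraction with $e''$. By Lemma \ref{PT} and Definition \ref{kernel}, only intervals contribute, and
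\[
\Res_{P_\tau}\gamma
=(-1)^{(k'-j)(k''-1)}\,\iota_{e''}\iota_{e'}\big(\varpi_{k'}c'\circ_j\varpi_{k''}c''\big)
=(-1)^{(k'-j)(k''-1)+k'}\,\gamma'\circ_j\gamma''.
\]
By Fubini's theorem, $\gamma'\circ_j\gamma''$ integrates to $m_{k',d'}\circ_jm_{k'',d''}$. Put $a=j-1$, $b=k''$ and $l=k'-j$. The sign becomes $-(-1)^{a+bl}$. Since $c_{k,d}$ is a cocycle, we obtain
\[
[D,m_{k,d}]+\sum_{a+b+l=k}\ \sum_{d'+d''=d}(-1)^{a+bl}\,m_{a+1+l,d'}\big(1^{\otimes a}\otimes m_{b,d''}\otimes1^{\otimes l}\big)=0,
\]
with $m_{1,0}=0$. This is the coefficient of $t^d$ in the assertion.
\end{proof}

\section{Quantum Sheaf Cohomology}

We now construct a kernel from an anomaly-free bundle.

\begin{subsec}\label{setup}{\bf The setting.}
Let $X$ be a Fano $n$-fold satisfying (\ref{index}), and $E$ a vector bundle of rank $r$. If $X$ is a flag variety, let $Y=X$. Otherwise let $i:X\to Y=\PP^N$ be the embedding by a very ample multiple of $-K_X$. Normalize degrees on $Y$ so that curves in $X$ have their anticanonical degrees.

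Let $M_{k,d}$ be the derived stack of stable maps to $X$.~\cite{STV} Define $M_\tau$ as in \S\ref{trees}, using derived fibre products over $X$; compare \cite{MR}. There are closed immersions $j:M_\tau\to P_\tau$. A family of sheaves or sections indexed by trees is called \emph{multiplicative} if it is compatible with contracting edges and grafting trees, as in (\ref{detglue}) and Definition \ref{kernel}. On derived stacks this includes coherent homotopies (\S\ref{mult}). We always obtain them by pulling back from smooth stacks, on which they are automatic (Lemma \ref{rigid}).
\end{subsec}

\begin{defn}\label{anomalyfree}
The bundle $E$ is \emph{anomaly-free} if
\[
[E]-[TX]-(r-n)=g^*\xi\quad\text{in }K_0(X)
\]
for a morphism $g$ to a flag variety and a class $\xi$ with $ch_0(\xi)=ch_1(\xi)=ch_2(\xi)=0$. An \emph{orientation} of $E$ is a multiplicative isomorphism $\delta(E)\cong\delta(TX)$ on the stacks $M_\tau$ that is the identity of $\OO$ on $M_{2,0}=X$.
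\end{defn}

{\it Remarks.}
(i) An anomaly-free bundle is omalous, and $\det E^\vee\cong K_X$. On a flag variety every omalous bundle is anomaly-free: take $g=\mathrm{id}$.
(ii) On any $X$, the bundle is anomaly-free if (\ref{omalous}) holds in the graded ring of the $\gamma$-filtration of $K_0(X)$, which agrees rationally with the Chow ring.~\cite{SGA6} Indeed, the difference above then lies in the third step of the filtration. That step is spanned by products of $\gamma$-classes of vector bundles, and every vector bundle is pulled back from a product of Grassmannians.
(iii) An orientation can be rescaled by a character of $H_2(X;\mathbb Z)$. This is how the K\"ahler parameters enter.

\begin{lemma}\label{orient}
Every anomaly-free bundle has an orientation.
\end{lemma}

\begin{proof}
Let $Y'$ be the target of $g$. The structure sheaves of Schubert varieties $W$ form a basis of $K_0(Y')$, and $ch(\OO_W)$ has leading term $[W]$. So $\xi$ is an integral combination of those with $\operatorname{codim}W\geq3$.

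The stack of all maps from curves in $\MM_\tau$ to $Y'$ is smooth. By homogeneity, the curves meeting such a $W$ have codimension at least two. Away from them $F(f^*\OO_W)$ vanishes on every vertex, which trivializes $\delta(\OO_W)$ multiplicatively. The trivialization and its compatibilities extend by Hartogs' theorem. Now pull back to $M_\tau$. Since $\delta$ is additive (\S\ref{mult}) and $F(\OO)=0$, we get $\delta(E)\cong\delta(TX)$. On constant maps every $F(f^*G)$ is zero, and all the isomorphisms used are identities.
\end{proof}

\begin{subsec}\label{berezinsec}{\bf The Berezin section.}
Let $\mc F_\tau$ be the stack classifying the following linear data:
\begin{itemize}
\item[$\cdot$] a rank $r$ bundle $E_e$ for every edge or leg $e$;
\item[$\cdot$] for every vertex $v$, a perfect complex $\Phi_v$ with maps to the adjacent $E_e$, such that the fibre $F_v$ of the map to the outgoing one has Tor-amplitude $[0,1]$ and rank $d_v$, and is zero if $d_v=0$.
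\end{itemize}
Edges are contracted by taking fibre products. Contracting all of them gives a complex $\Phi$ with maps to $E_0,\ldots,E_k$; let $F$ be the fibre of $\Phi\to E_0$.

The stack $\mc F_\tau$ is smooth. Indeed, complexes of amplitude $[0,1]$ form a smooth stack, with spaces of matrices as charts. The remaining data are sections of $E_{\mathrm{out}}^\vee\otimes F_v[1]$ and $\Phi_v^\vee\otimes E_e$, which are perfect complexes in degrees $\leq0$.

Locally write $\Phi=[K^0\to K^1]$, with the maps to $E_i$ defined on $K^0$, and with $K^0\to E_0$ surjective with kernel $K'$. Let $\beta_1,\ldots,\beta_l\in(K^0)^\vee$ be the components of the differential in a frame of $K^1$. For $a_i\in V_i=\Sym(E_i^\vee[1])$, put
\begin{equation}\label{b}
b(a_1,\ldots,a_k)=\int_{K'}a_1\wedge\cdots\wedge a_k\wedge\beta_1\wedge\cdots\wedge\beta_l\ \in\ V_0\otimes\Det F^\vee.
\end{equation}
The Berezin integral $\int_{K'}$ takes the part of top degree along $K'$, and the frame identifies $\Det(K')^\vee$ with $\Det F^\vee$.

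On the dense open set where all $H^1(F_v)$ vanish, (\ref{b}) is $\int_Fa_1\wedge\cdots\wedge a_k$. This is the integrand of \cite{KS}. It is independent of the presentation, and it is multiplicative by Fubini's theorem for Berezin integrals. By density both statements hold everywhere. So $b$ is a multiplicative section of $\mc H(V)\otimes\Det F^\vee$. It has degree zero and lowers the total fermion number by $d$.
\end{subsec}

\begin{lemma}\label{berezin}
The section $b$ determines a multiplicative section of $\mc H(V)\otimes\delta(E)(-2\Dt)$ on the stacks $M_\tau$.
\end{lemma}

\begin{proof}
Let $\mc B_\tau$ be the stack of rank $r$ bundles $G$ on curves in $\MM_\tau$, of degree $d_v$ on the vertex $v$, subject to the following open condition. On each irreducible component, either $G$ has degree at least two, or $G$ is trivial and there are at least three special points. This stack is smooth over $\MM_\tau$. By (\ref{index}), the assignments $G=f^*E$ and $\Phi_v=R\Gamma(C_v,G)$ define maps
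\[
M_\tau\to\mc B_\tau\to\mc F_\tau.
\]
The coefficients of (\ref{b}) are sums of minors of $K^0\to K^1\oplus E_1\oplus\cdots\oplus E_k$ that involve every column belonging to $K'$. At a point of $\mc B_\tau$, the kernel of this matrix on $K'$ is $H^0(C,G(-\sum_{i\geq0}p_i))$.

At a generic point of $\Dt$, the bundle has degree at least two on the tail. So it has two independent sections on the tail that vanish at the node, and they extend by zero. In a suitable frame of $K'$, two columns therefore vanish along the divisor. Thus $b$ vanishes to second order along $\Dt\subset\mc B_\tau$. The quotient is unique, hence multiplicative, and we pull it back to $M_\tau$.
\end{proof}

{\it Preparation.}
Suppose $Y\neq X$, and let $N$ be the normal bundle of $X$. It is globally generated, so $F(f^*N)$ is a vector bundle. Comparing tangent complexes shows that $M_\tau\to P_\tau\times_{\ev_0,Y}X$ is a quasi-smooth closed immersion with normal bundle $F(f^*N)$. Put $\nu=\delta(N)^{-1}$, so that $\delta(TX)=\delta(TY)\otimes\nu$.

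\begin{lemma}\label{push}
There is a multiplicative morphism $j_*(\mc H(V)\otimes\nu)\to\mc H(i_*V)$ on the stacks $P_\tau$. It restricts the inputs to $M_\tau$ and applies the trace of the above immersion to the output.
\end{lemma}

\begin{proof}
We reduce to regular immersions by letting the equations vary, in the spirit of \cite{KR}. Over $S=P_\tau$ we have the following data:
\begin{itemize}
\item[$\cdot$] for each edge or leg $e$, a quasi-smooth closed subscheme $X_e=S\times_{\ev_e,Y}X$ of $S$, with a vector bundle $E_e$ on it;
\item[$\cdot$] for each vertex $v$, a quasi-smooth closed subscheme $Z_v=S\times_{P_v}M_v$ of $X_{\mathrm{out}(v)}$, with $S$-morphisms $Z_v\to X_e$ for the incoming $e$.
\end{itemize}
The fibre product $Z_\tau$ of the $Z_v$ over the $X_e$ of the edges is $M_\tau$. Locally these data have a \emph{presentation}. It consists of equations $x_0$ for $X_0$ in $S$, equations $z_v$ for $Z_v$ in $X_{\mathrm{out}(v)}$, frames of the $E_e$, and matrices $L_e$ such that
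\[
x_e=L_e\cdot(x_{\mathrm{out}(v)},z_v)
\]
are equations for $X_e$ and $L_e$ induces the map $Z_v\to X_e$. Let $\mc S_\tau$ be the stack of all data of this shape that locally have a presentation, with the same numbers of equations. Let $U_\tau$ be the affine space with coordinates $x_0,z_v,L_e$.

{\it Step 1: $U_\tau\to\mc S_\tau$ is smooth and surjective.}
Fix data over a derived affine scheme $S$. For a subscheme $Z$ among them, let $I_Z$ be the fibre of $\OO_S\to\OO_Z$. It is perfect and lies in degrees $\leq0$. We choose a presentation starting from the root. The equations $x_0$ and $z_v$ are sections of powers of $I_{X_0}$ and $I_{Z_v}$. A row of $L_e$, with the corresponding equation of $X_e$, is a section of the fibre of
\[
\OO_S^{\,w}\oplus I_{X_e}\to I_{Z_v},
\]
where $w$ is the number of equations $(x_{\mathrm{out}(v)},z_v)$. This fibre lies in degrees $\leq0$, because these equations generate $I_{Z_v}$. A frame is a section of $E_e^r$, regarded as an $\OO_S$-module. At each stage we choose a section of a perfect complex in degrees $\leq0$, subject to the open condition that a map of perfect complexes be invertible. Such choices form a smooth stack over $S$. This proves the claim, and $\mc S_\tau$ is a smooth (higher) Artin stack.

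{\it Step 2: the morphism on $\mc S_\tau$.}
On $U_\tau$, both $X_0$ and $Z_\tau$ are linear subspaces. Let $c$ be the codimension of $Z_\tau$ in $X_0$, and $\nu$ the determinant of its normal bundle, placed in degree $c$. The regular immersion has its canonical trace $\OO_{Z_\tau}\otimes\nu\to\OO_{X_0}$. On the Koszul complex of the $z_v$, this extracts the coefficient of the top exterior power. Restriction of the inputs, evaluation and trace define
\[
\mc G_\tau:=j_*\big(\mc Hom(\textstyle\bigotimes_aV_a,V_0)\otimes\nu\big)\longrightarrow
\mc G'_\tau:=\mc Hom\big(\bigotimes_ai_*V_a,\ i_*V_0\big).
\]

{\it Step 3: multiplicativity.}
Cut $\tau$ into pieces $\sigma_1,\ldots,\sigma_s$. A map $\bigotimes\mc G_{\sigma_l}\to\mc G'_\tau$ is a map
\[
\textstyle\bigotimes_l\mc G_{\sigma_l}\otimes\bigotimes_ai_*V_a\to i_*V_0.
\]
Work in fermion number $p$ and remove the shift $[p]$ from both sides. The source is supported on $Z_\tau$ and lies in degrees $\leq c$. The target is a sheaf of depth $c$ along $Z_\tau$. So all negative local Ext groups vanish. Hence Lemma \ref{rigid} applies, and equality of two such maps can be tested on $U_\tau$.

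There we use Koszul complexes. Compatibility with contracting an edge is immediate. For grafting along $e$, the trace of $Z''\subset X_e$ is $\OO_{X_e}$-linear. So applying it and then restricting to $Z'$ amounts to restricting to $Z'\times_{X_e}Z''=Z_\tau$ and extracting the top coefficient in the variables of $Z''$. Following this with the trace of $Z'$ gives the trace of $Z_\tau$.

Finally, pull back along $P_\tau\to\mc S_\tau$. Direct images along closed immersions commute with derived base change.
\end{proof}

\begin{subsec}\label{construction}{\bf The kernel of an oriented bundle.}
Let $E$ be anomaly-free and oriented. Lemma \ref{berezin} and the orientation give a multiplicative section of $\mc H(V)\otimes\delta(TX)(-2\Dt)$.

If $Y=X$, this is already a holomorphic kernel for $\mc V=V$, and $A$ is the Dolbeault algebra $\Omega^{0,*}(X;\wedge^*E^\vee)$. Otherwise, let $\mc V$ be the resolution of $i_*V$ given by the minimal free resolutions of the graded modules $\bigoplus_{l\geq0}H^0(X,\wedge^pE^\vee(l))$. Lemma \ref{push} gives a multiplicative section of $\mc H(\mc V)\otimes\delta(TY)(-2\Dt)$. By Lemma \ref{strict} it is represented by a kernel, unique up to homotopy.

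In both cases $m_{k,d}$ lowers the total fermion number by $d$. So it vanishes unless $d$ is an integer at most $kr$, and each $m_k$ is a polynomial in $t$. For $t\in\C$, define the \emph{quantum sheaf cohomology}
\[
QH_t(X,E)=H(A,m_1).
\]
\end{subsec}

\begin{theorem}\label{main}
Let $X$ be a Fano manifold without rational curves of anticanonical degree one, and $E$ an anomaly-free vector bundle on $X$. Then $E$ has an orientation, and for each orientation the following hold.

(a) The product $m_2$ makes $QH_t(X,E)$ a finite-dimensional, graded commutative, associative, unital Frobenius algebra (possibly zero). Up to isomorphism it does not depend on the kernel chosen in \S\ref{construction}.

(b) The algebra $QH_0(X,E)$ is $H^*(X,\wedge^*E^\vee)$ with the cup product. For every $t$ there is a spectral sequence of algebras from $H^*(X,\wedge^*E^\vee)$ to $QH_t(X,E)$.

(c) Suppose $H^q(X,\wedge^pE^\vee)=0$ for $q-p$ odd. Then $H(A[t],m_1)$ is a free $\C[t]$-module with fibres $QH_t(X,E)$. It is thus a flat deformation of the Frobenius algebra $H^*(X,\wedge^*E^\vee)$.
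\end{theorem}

\begin{proof}
The orientation is given by Lemma \ref{orient}. By Theorem \ref{Ainfty} for $k\leq3$, $m_1$ is a differential and $m_2$ induces a commutative, associative product on its cohomology.

(b) On $M_{2,0}=X$, the section $b$ is the wedge product, and the orientation and the trace are identities. So $c_{2,0}$ represents the multiplication of $i_*V$, which gives the first assertion. Filter $A$ by the subspaces of fermion number $\leq p$. This filtration is finite and compatible with $m_1$ and $m_2$, and the associated graded operations are $D$ and $m_{2,0}$. This gives the spectral sequence, and also finite-dimensionality.

(a) Let $u\in A$ be a $D$-cocycle of fermion number zero representing $1$. Then $m_1u=0$, since there are no negative fermion numbers. The chain map $m_2(u,\,\text{-}\,)$ is a quasi-isomorphism on the associated graded, so multiplication by $[u]$ is bijective on $QH_t$. Choose $\epsilon$ with $[u]\epsilon=[u]$. Then $[u]\epsilon a=[u]a$ for all $a$, so $\epsilon$ is a unit.

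Fix $\det E^\vee\cong K_X$. On the part of $(A,D)$ of fermion number $r$, choose a chain map $\tr$ to $\C[r-n]$ inducing the Serre trace on $H^n(X,K_X)$. Extend it by zero. The operations $m_{1,d}$ never take values in fermion number $r$, so $\tr\circ\,m_1=0$. The pairing $\tr\circ\,m_2$ defines a filtered chain map from $A$ to its shifted dual. On the associated graded it is a quasi-isomorphism, by Serre duality. Hence $\tr(ab)$ is a perfect pairing on $QH_t$.

Two choices of kernel are joined by a kernel with coefficients in $\C[s,ds]$. The proof of Theorem \ref{Ainfty} applies over this differential graded algebra. The evaluations $A[s,ds]\to A$ at $s=0,1$ respect $m_1$ and $m_2$, and are filtered quasi-isomorphisms.

(c) Give $t$ fermion number one. Then $H=H(A[t],m_1)$ is graded by nonnegative fermion numbers. By the long exact sequence for multiplication by $t$, the hypothesis makes $t$ surjective on $H^{\mathrm{odd}}$ and injective on $H^{\mathrm{even}}$. So $H^{\mathrm{odd}}=0$ and $H$ is free. Its formation therefore commutes with specializing $t$.
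\end{proof}

\section{Comparisons and Examples}

\begin{theorem}\label{GW}
Let $X$ be as in Theorem \ref{main}, and give $E=TX$ the identity orientation. Then $QH_t(X,TX)$ is isomorphic to the small quantum cohomology of $X$, with the Novikov variable of a class $\beta$ set equal to $t^{-K_X\cdot\beta}$.
\end{theorem}

\begin{proof}
The algebra depends only on $m_1$ and $m_2$, so we consider only trees with at most two inputs. Lemma \ref{strict} holds for these with the same proof. We first show that $b$ has no poles, coherently in $\tau$. For this we need a smooth stack that remembers $df$.

{\it Step 1.}
Over $\mc B_\tau$, let $\bar C=\operatorname{Proj}\bigoplus_{l\geq 0}H^0(C,(\det G)^l)$. This contracts the components on which $G$ is trivial. The family is flat because the corresponding $H^1$ vanish, and $G$ descends to it. Let $\mathbb L$ be its relative cotangent complex. Let $\mc A_\tau$ classify points of $\mc B_\tau$ together with a map $\rho:G^\vee\to\mathbb L$ such that $\mc H^0(\cone\rho)$ has finite support in each fibre. A stable map factors through $\bar C$, and $\rho=df$ lifts $M_\tau\to\mc B_\tau$ to $\mc A_\tau$.

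Locally on $\mc B_\tau$, the complex $R\Gamma(\bar C,G\otimes\mathbb L)$ is a complex of vector bundles in degrees $\leq1$. So $\mc A_\tau$ is locally the colimit of the Artin stacks defined by its brutal truncations. All of these are smooth over $\MM_\tau$, since the obstruction space for deforming $(G,\rho)$ is
\[
H^1(\bar C,G\otimes\cone\rho)=0.
\]
Hence Lemma \ref{rigid} applies to sections of vector bundles on $\mc A_\tau$, and identities between them can be checked on generic curves.

{\it Step 2.}
The map $\rho$ induces
\[
T_{\MM_\tau}[-1]\to R\Gamma\big(C,G(-\textstyle\sum p_i)\big),
\]
and by stability this is injective on $H^0$, the infinitesimal automorphisms. If $\tau$ has a vertex with $k_v=1$, the generic curve has such an automorphism. As in Lemma \ref{berezin}, a column of every minor then vanishes, so $b=0$ on $\mc A_\tau$.

The remaining trees have one vertex and two inputs. There $\Theta=\cone(T_{\MM_2}[-1]\to\Phi)$ has amplitude $[0,1]$ and maps to $E_0,E_1,E_2$. So it has its own Berezin section $b^\Theta$. It takes values in the line $\delta(G)\otimes\omega_{\MM_2}$, which $\varpi_2$ identifies with $\delta(G)(-\Ds-2\Dt)$ by the proof of Lemma \ref{PT}. On smooth curves $\Theta=\Phi$. Hence $b^\Theta$ is the quotient of $b$ by $\Ds+2\Dt$.

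Let $\mc I_\tau=\OO(-\Ds)$ for these trees, and $\mc I_\tau=0$ for the others. We have shown that the section of Lemma \ref{berezin} lifts multiplicatively to the tensor product with $\mc I$. The same is then true after applying Lemma \ref{push}. It is therefore represented by a kernel with $c_{1,d}=0$ and with $\gamma_{2,d}$ free of poles. So $m_1=D$. Moreover, on $M=M_{2,d}$ the complex $\Theta$ is the tangent complex. Thus $m_{2,d}$ acts on cohomology by pulling back to $M$, applying $b^\Theta$, taking the trace and integrating.

{\it Step 3.}
Let $P'=(P_{2,d}\times_YX)\times X\times X$, and embed $j':M\to P'$ using $\ev_1$ and $\ev_2$. Let $\mc N$ be the normal bundle, of rank $c$. The map $j'$ factors through the graph $M\to M\times X\times X$. This is a base change of a diagonal, so its trace followed by integration over $X\times X$ is the identity. Traces compose and commute with base change, by the argument of Lemma \ref{push}. So we may compute on $P'$. Formula (\ref{b}) for $\Theta=[TP'\to\mc N]$ gives
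\[
m_{2,d}(a_1,a_2)=\ev_{0*}(a_1\wedge a_2\wedge\kappa),
\]
where $\kappa\in H^c(P',\Omega^c)$ is the trace of the section $dz_1\wedge\cdots\wedge dz_c$ of $\det\mc N\otimes\Omega^c_{P'}$, for local equations $z$ of $M$.

We claim that $\kappa$ is the Chern character $ch_c(j'_*\OO_M)$, defined by the Atiyah class. Both classes are defined with supports in $M$ and commute with base change. So it suffices to compare them on the smooth stack of quasi-smooth subschemes of codimension $c$, with its atlas $\C^c$ as in Lemma \ref{push}. By depth, $H^c$ with supports injects into the same group on the atlas. There both are the class of the origin.~\cite{ALJ} By the virtual Riemann--Roch theorem, $ch_c(j'_*\OO_M)=j'_*[M]^{\mathrm{vir}}$.~\cite{Khan}

Thus $m_{2,d}$ is the degree $d$ part of the quantum product, up to the normalizations of integrals and cycle classes. These contribute a fixed constant for each dimension and codimension, hence a factor $\mu^d$ with $\mu\neq0$. It is removed by rescaling $H^q(X,\Omega^p)$ by $\mu^p$.
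\end{proof}

The next result is in the setting of the half-linear $\sigma$-models of \cite{BW}.

\begin{prop}\label{zero}
Let $E$ be an omalous bundle on a flag variety $Y$, and $s$ a section of $E$. The kernel of \S\ref{construction} is also a kernel for the Koszul complex $(V,\iota_s)$. For every $t$, the cohomology of $m_1+\iota_s$ is a graded commutative unital Frobenius algebra. If $E=E'\oplus N$, and $s$ is a transverse section of $N$ with zero locus $Z$, then at $t=0$ this algebra is $H^*(Z,\wedge^*E'^\vee|_Z)$.
\end{prop}

\begin{proof}
In the notation of (\ref{b}), $f^*s$ is a section of $K^0$ annihilated by all $\beta_i$. Contraction with it is a derivation, and $\int_{K'}$ intertwines it with contraction by its value at $p_0$. Hence $b$ is a chain map for $\iota_s$, and Theorem \ref{Ainfty} applies. Since $\iota_s$ lowers the fermion number, the proof of Theorem \ref{main}a is unchanged. Finally, $(V,\iota_s)$ resolves $\Sym(E'^\vee[1])|_Z$.
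\end{proof}

{\it Remark.}
Here $Z$ need not be Fano. For a smooth quintic in $\PP^4$ one may take $N=\OO(5)$, and for $E'$ the kernel of any surjection $\OO(1)^5\to\OO(5)$.

\begin{example}\label{vanishing}{\bf The case $E=\OO(1)^{n+1}$ on $\PP^n$.}
The bundle is omalous by the Euler sequence. The algebra (\ref{classical}) is spanned by $1$ and a generator $\alpha$ of $H^n(\wedge^{n+1}E^\vee)=H^n(K)$. Only lines, which have $d=n+1$, can contribute to $m_1\alpha$.

The fibre of $\ev_0:P_{1,n+1}\to\PP^n$ over $x$ is the blow-up of $\PP^n$ at $x$, and $\ev_1$ is the blow-down. On $\wedge^{n+1}E^\vee$, the section $b$ is the determinant of $H^0(C,f^*E(-p_0))\to E_1$. It is invertible off the exceptional divisor. So $\gamma_{1,n+1}$ is a map from $\ev_1^*K$ to the canonical bundle of the fibre that is invertible off that divisor. It is therefore a nonzero constant multiple of the pullback of top forms. Hence
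\[
m_1\alpha=\lambda\,t^{n+1}\cdot1,\qquad\lambda\neq0,
\]
and $QH_t(\PP^n,E)=0$ for $t\neq0$. In particular, Theorem \ref{main}c fails without its parity hypothesis.
\end{example}

\begin{example}\label{products}{\bf Deformed tangent bundles of $\PP^{n_1}\times\cdots\times\PP^{n_l}$.}
Let $E$ be a vector bundle defined by
\[
0\to\OO^l\to\widehat E=\bigoplus_a\OO(H_a)^{n_a+1}\to E\to0.
\]
The first map sends $\sigma\in\C^l$ to a section $s_\sigma=(L_a(\sigma)x_a)_a$. Here $x_a$ is the column of homogeneous coordinates of the $a$-th factor, and $L_a(\sigma)$ is a square matrix of linear forms. We claim that
\begin{equation}\label{DGKSring}
QH_t(X,E)\cong\C[\sigma_1,\ldots,\sigma_l]\big/\big(\det L_a(\sigma)-\lambda_at^{n_a+1}\big)_{a=1,\ldots,l}
\end{equation}
for nonzero constants $\lambda_a$ depending on the orientation. This is the ring of \cite{DGKS}, first found on $\PP^1\times\PP^1$ in \cite{ABS,KS}.

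Apply Proposition \ref{zero} to $\widehat E$ and $s_\sigma$, over the ring $\C[\sigma]$, with each $\sigma_a$ of fermion number one. This gives an $A_\infty$-algebra $\widehat A[\sigma]$. The inclusion of $\wedge^*E^\vee$ in $(\wedge^*\widehat E^\vee[\sigma],\iota_{s_\sigma})$ is a quasi-isomorphism, as one sees by splitting the sequence locally. Since $F(\OO)=0$, we have $F(f^*\widehat E)=F(f^*E)$, so the inclusion respects the Berezin sections. Hence $QH_t(X,E)$ is the cohomology of $\widehat A[\sigma]$, and it receives an algebra map from $\C[\sigma]$.

On $\PP^{n_a}$, the intermediate terms of the Koszul complex have no cohomology. So the form $\alpha_a$ of Example \ref{vanishing} extends, by terms of lower exterior degree, to a cochain $\tilde\alpha_a$ for which $(\dbar+\iota_{s_\sigma})\tilde\alpha_a$ is a polynomial of degree $n_a+1$ in the entries of $L_a$. This polynomial is nonzero on invertible matrices, for which the Koszul complex is exact. After scaling, it is $\det L_a$. Because $E$ is locally free, the $l$ polynomials $\det L_a(\sigma)$ have no common zero except the origin, and so they form a regular sequence. The K\"unneth formula now gives (\ref{DGKSring}) for $t=0$.

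A curve of multidegree $(e_1,\ldots,e_l)$ has $(n_b+1)e_b$ Berezin variables in the $b$-th summand of $\widehat E$. The cochain $\tilde\alpha_a$ involves only the $a$-th summand. So only lines in the $a$-th factor contribute to its differential, and only through $\alpha_a$. By Example \ref{vanishing},
\[
(m_1+\iota_{s_\sigma})\tilde\alpha_a=\det L_a(\sigma)-\lambda_at^{n_a+1},\qquad\lambda_a\neq0.
\]
Thus the right side of (\ref{DGKSring}) maps to the left side. The map is surjective on the associated graded spaces, and by Theorem \ref{main}c the two sides have the same dimension. This proves the claim.
\end{example}

\titleformat{\section}[block]{\sc\large\filcenter}{Appendix \S\thesection.}{.5em}{}
\appendix

\section{Multiplicative Sheaves}

\begin{subsec}\label{mult}{\bf Definitions.}
Let $\TT$ be the following colored operad in sets. Its colors are trees. An operation $(\sigma_1,\ldots,\sigma_s)\to\tau$ consists of cutting some edges of $\tau$, contracting some others, and identifying the resulting \emph{pieces} with $\sigma_1,\ldots,\sigma_s$.

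A \emph{system} of stacks assigns a stack $S_\tau$ to every tree and, functorially, a map $S_\tau\to S_\sigma$ to every piece. All the families of stacks indexed by trees in this paper are systems. A \emph{multiplicative sheaf} on a system is a $\TT$-algebra lying over it in the symmetric monoidal $\infty$-category of stacks equipped with a quasi-coherent complex. It thus consists of complexes $\mc G_\tau$ and coherently compatible maps
\[
\mc G_{\sigma_1}\otimes\cdots\otimes\mc G_{\sigma_s}\to\mc G_\tau\quad\text{on }S_\tau.
\]
A \emph{multiplicative section} is a morphism $\OO\to\mc G$. Multiplicative sheaves can be tensored, pulled back and pushed forward, since these functors are lax monoidal. We use the same terms for complexes graded by fermion number.

The sheaves $\mc H(\mc V)$ are multiplicative under composition, and $\OO(\Dt)$ is multiplicative by \S\ref{trees}. The complex $F(G)$ is filtered, with graded pieces the complexes $F(G)$ of the vertices. By the additivity theorem, it is coherently the sum of these pieces in the $K$-theory space. Moreover $\Det$ is a natural map of connective spectra from $K$-theory to invertible complexes.~\cite{STV,Heleodoro} Hence $\delta(G)$ is multiplicative, and it takes exact triangles in $G$ to tensor products of multiplicative sheaves.
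\end{subsec}

\begin{lemma}\label{rigid}
Suppose $\Ext^{<0}(\bigotimes_l\mc G_{\sigma_l},\mc G'_\tau)=0$ for every operation of $\TT$. Then a morphism of multiplicative sheaves $\mc G\to\mc G'$ is the same as a family of morphisms $\mc G_\tau\to\mc G'_\tau$ in the derived categories that commute with the structure maps.
\end{lemma}

\begin{proof}
The bar resolution of $\mc G$ expresses the space of morphisms as the totalization of a cosimplicial space. Its terms are limits of the mapping spaces from $\bigotimes_l\mc G_{\sigma_l}$ to $\mc G'_\tau$. These are discrete by hypothesis, so the totalization is the equalizer of the first two coface maps.
\end{proof}

\begin{lemma}\label{strict}
Every multiplicative section of $\mc H(\mc V)\otimes\delta(TY)(-2\Dt)$ on the stacks $P_\tau$ is represented by a kernel. Two kernels representing the same section are the values at $s=0,1$ of a kernel with coefficients in $\C[s,ds]$. If the section lowers fermion numbers by $d$, these kernels can be chosen to do so too.
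\end{lemma}

\begin{proof}
The Dolbeault complexes $\mc K_\tau$ form a differential graded $\TT$-algebra. It computes the derived global sections, with their multiplicative structure. For the last assertion, replace it by the subalgebra that lowers fermion numbers by $d$. A kernel is a strict map from the constant algebra $\C$ to $\mc K$. A multiplicative section is a map $\C\to\mc K$ in the $\infty$-category of $\TT$-algebras. In characteristic zero, that $\infty$-category is the localization of the category of differential graded $\TT$-algebras at the quasi-isomorphisms.~\cite{Hinich}

We resolve $\C$ by the cubes of Boardman and Vogt.~\cite{BV} Let $\mc W_\tau$ be the cellular chains of the cube $[0,1]^{\mathrm{edges}(\tau)}$. Contracting an edge acts as the inclusion of the face $0$, and cutting it as the inclusion of the face $1$. Then $\mc W$ is free, as a graded algebra, on the top cells, and it is a cofibrant resolution of $\C$. So the section is represented by a map $\mc W\to\mc K$. This is a family of elements $c_\tau\in\mc K_\tau$, of degree minus the number of edges and equivariant under isomorphisms of trees, with
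\begin{equation}\label{cube}
Dc_\tau=\sum_e\pm\big(c_{\tau/e}|_{P_\tau}-c_{\tau'}\circ c_{\tau''}\big).
\end{equation}
Here $\tau'$ and $\tau''$ are the pieces obtained by cutting $e$. We must arrange that $c_\tau=0$ whenever $\tau$ has an edge.

Let $m$ be a common denominator of the degrees, and call $k-1+md$ the \emph{size} of a tree. It is a positive integer, additive under grafting. Suppose our goal is reached in sizes less than $\ell$, and fix $(k,d)$ of size $\ell$. Write $\mc K^{(j)}$ for the sum of the $\mc K_\tau$ over trees of this type with $j$ edges, and $c^{(j)}$ for the corresponding component of $c$. The alternating sum of restrictions gives a complex
\[
\mc K^{(0)}\xrightarrow{\ \partial\ }\mc K^{(1)}\xrightarrow{\ \partial\ }\mc K^{(2)}\to\cdots.
\]
By \S\ref{trees}, it is the Mayer--Vietoris complex of smooth forms on the strata of a simple normal crossings divisor. It is exact at $\mc K^{(j)}$ for $j\geq1$: locally one extends forms using the coordinate projections, and then one uses a partition of unity.

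If $\tau$ has at least two edges, one of $\tau',\tau''$ has an edge, so the products in (\ref{cube}) vanish. Thus $Dc^{(j+1)}=\pm\partial c^{(j)}$ for $j\geq1$. Take the largest $j\geq1$ with $c^{(j)}\neq0$. Then $c^{(j)}=\partial h$ for some $h$, which we average over $S_k$. Subtracting the total coboundary of $h$ kills $c^{(j)}$ and changes $c^{(j-1)}$ by $\pm Dh$. This is a homotopy on the subalgebra of $\mc W$ generated in sizes $\leq\ell$, constant in smaller sizes. It extends to $\mc W$, since the inclusion of that subalgebra is a cofibration. Finitely many such steps reach the goal in size $\ell$. Each size is modified only finitely often, so the induction produces a kernel.

Two kernels representing the same section are joined by a map $\mc W\to\mc K[s,ds]$. Apply the same procedure to it. The elements $c^{(j)}$ with $j\geq1$ vanish at both endpoints, so $h$ and the extended homotopies can be chosen trivial there.
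\end{proof}

\end{document}
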